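\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\TM}{\mathsf{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\jcb}[1]{\|#1\|_{jcb}}
\newcommand{\sdp}[1]{\|#1\|_{sdp}}
\newcommand{\col}[1]{\|#1\|_{c}}

\begin{document}
\title{\bf Sharp Undecidability Thresholds for Completely Bounded Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Grothendieck theorems of Pisier and Shlyakhtenko~\cite{PS02} and of Haagerup and Musat~\cite{HM08} show that a semidefinite program approximates the jointly completely bounded norm of a bilinear form to within a constant factor. We prove that in both settings no algorithm, whatever its running time, guarantees a better factor than this program. In particular, approximating the entangled bias of quantum XOR games passes from polynomial time to undecidable exactly at the operator space Grothendieck constant.
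\end{abstract}

\section{Introduction}

Grothendieck's theorem~\cite{Gro53} can be read as an approximation algorithm, since it compares a norm that is hard to compute with the value of a semidefinite program. The same is true of its operator space versions. For a bilinear form $u:E\times F\to\C$ on operator spaces, let $\jcb{u}=\sup_d\|u_d\|$, where $u_d:M_d(E)\times M_d(F)\to M_d\otimes M_d$ is the amplification of $u$. Let $\sdp{u}$ be the supremum of $|\sum_i u(x_i,y_i)|$ over finite sequences for which, for some $t_i>0$,
\begin{equation}\label{eq:cons}
\max\Big\{\Big\|\sum_i x_ix_i^*\Big\|,\ \Big\|\sum_i t_i^2x_i^*x_i\Big\|,\ \Big\|\sum_i t_i^{-2}y_iy_i^*\Big\|,\ \Big\|\sum_i y_i^*y_i\Big\|\Big\}\le 1 .
\end{equation}
One always has $\jcb u\le\sdp u$. Pisier and Shlyakhtenko~\cite{PS02} proved a converse for exact spaces, which gives $\sdp u\le4\jcb u$ on subspaces of matrix algebras. Haagerup and Musat~\cite{HM08} proved that $\sdp u\le 2\jcb u$ on $C^*$-algebras. We denote by $K\le2$ the best constant in the latter inequality. Regev and Vidick gave elementary and quantitative proofs of both theorems~\cite{RV14}. They also used the second theorem to approximate the entangled bias of quantum XOR games, and asked how hard this bias is to approximate~\cite{RV15}.

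For bounded forms the corresponding question has a sharp answer. Raghavendra and Steurer~\cite{RS09} showed that beating the classical Grothendieck constant is NP-hard under the Unique Games Conjecture (for which see now~\cite{Ope26}), and Bri\"et, Regev and Saket~\cite{BRS17} proved tight NP-hardness in the non-commutative case. Much less is known in the presence of entanglement, where unique games are easy~\cite{KRT10}. The theorem $\mathrm{MIP}^*=\mathrm{RE}$~\cite{JNV20}, combined with~\cite{Har17}, separates the tensor product and commuting operator biases of quantum XOR games by an unspecified amount. Entangled smooth label cover is undecidable~\cite{CMPS25}, and so is approximating tilted XOR games to within an additive constant of about $10^{-8}$~\cite{CCT26}. The hardness results of~\cite{MS25}, modeled on the sharp classical ones, concern a restricted class of strategies and assume a quantum unique games conjecture.

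Here we determine the threshold for both Grothendieck theorems, unconditionally. On matrix algebras, every factor above $K$ is achievable in polynomial time, and every factor below $K$ is as hard as the halting problem. On subspaces of matrix algebras the same happens at the factor $4$. The first statement comes from the following theorem, which converts any gap between the two norms into undecidability and so requires no knowledge of the value of $K$.

\begin{theorem}\label{thm:main}
Let $u$ be a jointly completely bounded form on a pair of $C^*$-algebras, and let $\eps>0$. There is an algorithm that, given a Turing machine $\TM$, outputs an integer $N$ and a form $u_\TM$ on $M_N\times M_N$ with coefficients in $\Q(i)$ such that
\begin{align*}
\jcb{u_\TM}&\ge\sdp u-\eps&&\text{if $\TM$ halts,}\\
\jcb{u_\TM}&\le\jcb u+\eps&&\text{if $\TM$ does not halt.}
\end{align*}
The lower bound is witnessed by a maximally entangled state.
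\end{theorem}

The algorithm is far from efficient, but this does not matter for undecidability. Its main ingredient is a way of amplifying gaps by free products. From~\cite{JNV20} we get a subspace $V$ of a finite group algebra that contains a unitary with matrix coefficients if $\TM$ halts, and otherwise fails to by a very small margin. In a free product of $k$ copies, the space $V_1\cdots V_k$ still contains a unitary in the first case. In the second case its bounded elements behave like operator-valued semicircular elements in the variables of a typical factor. On such elements, replacing each letter $g$ of that factor by $\sum_i x_i\otimes g^{(i)}$, where the $g^{(i)}$ are free copies of $g$, is almost a homomorphism. This turns a strategy for $u_\TM$ into one for $u$.

The passage from a semidefinite gap to hardness is modeled on~\cite{RS09}, and the encoding of constraints in a linear subspace follows~\cite{BRS17}. The weights $t_i$ are removed using the main theorem of~\cite{RV14}.

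\paragraph{Organization of the paper.} Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}. Section~\ref{sec:thresholds} establishes the threshold for $C^*$-algebras, with consequences for Tsirelson's problem and for dimension bounds, and then the threshold for exact spaces. Auxiliary claims are proved in Appendix~\ref{app}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\paragraph{Notation.} Let $L(G)$ be the von Neumann algebra of a group $G$. For $a=\sum_v v\otimes a(v)$ in $L(G)\otimes M_d$, put $\tau(a)=a(e)$ and $a^\circ=a-\tau(a)$. Conjugating all entries of all coefficients defines an antilinear $*$-automorphism $a\mapsto\bar a$. The algebra $M_d$ carries its normalized trace, and any additional matrix indices carry the unnormalized one. Together with $\tau$ these define a trace $\tr$, to which the norms $\|\cdot\|_q$ and inner products refer. The letter $C$ stands for universal constants.

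The next claim is our only use of $\mathrm{MIP}^*=\mathrm{RE}$. It is proved in Appendix~\ref{app:start}.

\begin{claim}\label{clm:start}
From $\TM$ one can compute a finite abelian group $H$ of order $n$, a subspace $V\subseteq\C[H]$ defined over $\Q(i)$ with $\tau(V)=0$, and a rational $\eta>0$, with the following properties. If $\TM$ halts, then $V\otimes M_d$ contains a unitary for some $d$. If $\TM$ does not halt, then every rectangular matrix $m$ with entries in $V$ satisfies
\begin{equation}\label{eq:gap}
\|(mm^*)^\circ\|_2^2+\|(m^*m)^\circ\|_2^2\ \ge\ \eta\,\|m\|_4^4 .
\end{equation}
\end{claim}

\paragraph{Free products and derivatives.} Let $G=H_1*\cdots*H_k$ be a free product of copies of $H$, and let $V_p\subseteq\C[H_p]$ be the copy of $V$. A \emph{letter} is a non-identity element of some $H_p$, and $p$ is its \emph{index}. For an interval $W\subseteq[k]$ let $G_W=*_{p\in W}H_p$. A \emph{$W$-block} of a reduced word $v$ is a maximal subword with indices in $W$, and $\#_W(v)$ is the number of these blocks. We write $p$ for $\{p\}$, so the length of $v$ is $|v|=\sum_p\#_p(v)$.

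Let $\cT_W$ be the set of words, including $e$, that do not end in a letter of $G_W$. Then $\ell_2(G)=\ell_2(\cT_W)\otimes\ell_2(G_W)$, and in this decomposition left convolution by $a$ is
\[
\iota_W(a)=\sum_{g\in G_W}g\otimes a_g,\qquad a_g=\big[a(\alpha g\beta^{-1})\big]_{\alpha,\beta\in\cT_W}.
\]
Thus $\iota_W$ is a $*$-homomorphism. Put $\partial_Wa=\iota_W(a)^\circ$, the sum over $g\neq e$. This is a group version of Voiculescu's free difference quotient~\cite{Voi98}. A triple $(\alpha,g,\beta)$ with $g\neq e$ is the same as a word with one marked $W$-block, so
\begin{equation}\label{eq:number}
\|\partial_Wa\|_2^2=\sum_v\#_W(v)\,\|a(v)\|_2^2 .
\end{equation}

For $W=[l,r]$ with $l<r$, let $V_W=V_l\cdots V_r+(V_l\cdots V_r)^*$; the two summands are orthogonal. Let $P_W$ be the orthogonal projection on $\ell_2(G)$ that applies the projection onto $V_W$ to every $W$-block. Explicitly, on the span of the words with a given sequence of indices, $P_W$ vanishes unless every $W$-block has indices $l,\dots,r$ or $r,\dots,l$. In that case it projects the letters of ascending blocks onto $V$ and those of descending blocks onto $V^*$.

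\begin{claim}\label{clm:exp}
Let $h\in\C[G]\otimes M_d$ be self-adjoint and let $t$ be real.
\begin{enumerate}
\item $\|\partial_We^{ith}\|_q\le2|t|\,\|\partial_Wh\|_q$ for $q=2,4$.
\item If $P_Wh=h$, then $\|(1-P_W)e^{ith}\|_2\le t^2\|\partial_Wh\|_4^2$.
\end{enumerate}
\end{claim}

\begin{proof}
Write $\iota_W(h)=h_e+m$ with $m=\partial_Wh$. The first item follows from Duhamel's formula
\[
\iota_W(e^{ith})=e^{ith_e}+i\int_0^te^{i(t-s)h_e}\,m\,e^{is(h_e+m)}\,ds,
\]
since $e^{ith_e}$ has no component with $g\ne e$. For the second, apply the formula again to the last factor. The term linear in $m$ has entries in $V_W$, and by H\"older's inequality the remainder has $2$-norm at most $t^2\|m\|_4^2/2$. It remains to note that, for any $a$, the distance from $\partial_Wa$ to the matrices with entries in $V_W$ is at least $\|(1-P_W)a\|_2$. This is the inequality $1-\prod_jp_j\le\sum_j(1-p_j)$, applied to the commuting projections that act on the individual blocks.
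\end{proof}

The following lemma carries out the amplification. Its bound does not depend on the number of factors, so the derivative at a typical position is arbitrarily small, however small $\eta$ is.

\begin{lemma}\label{lem:chain}
Suppose that $\TM$ does not halt. Let $F$ be a finite matrix over $L(H_1*\cdots*H_w)$ with $\|F\|\le1$, and let $F^+$ be its entrywise projection onto $V_1\cdots V_w$. Then
\[
\sum_{p=1}^w\|\partial_pF^+\|_4^4\le\frac{39n}{\eta}\,\|F\|_2^2 .
\]
\end{lemma}

\begin{proof}
We move the letters into the column index one at a time, starting with $F_w=F$. Given a matrix $F_p$ over $L(G_{[1,p]})$, let $(e_i)$ be an orthonormal basis of $V_p$ and let $\cE$ be the conditional expectation onto $L(G_{[1,p-1]})$. Define
\[
g_i=\cE(F_pe_i^*),\qquad F_{p-1}=(g_1\ \ g_2\ \ \cdots),\qquad Y_p=\sum_ig_ie_i .
\]
Since $\cE(e_ie_j^*)=\delta_{ij}$, the matrix $Y_p$ is the entrywise orthogonal projection of $F_p$ onto the left module $L(G_{[1,p-1]})V_p$, and $F_{p-1}F_{p-1}^*=\cE(Y_pY_p^*)\le\cE(F_pF_p^*)$. Hence every $F_p$ is a contraction. Also $\|Y_p\|^2\le n$, because $\sum_ie_i^*e_i\le n$. The numbers
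\[
\Delta_p=\|F_p-Y_p\|_2^2=\|F_p\|_2^2-\|F_{p-1}\|_2^2
\]
have sum at most $\|F\|_2^2$.

Write $Y_pY_p^*=F_{p-1}F_{p-1}^*+Z_p$, where $Z_p=\sum_{i,j}g_i(e_ie_j^*)^\circ g_j^*$ and $\cE(Z_p)=0$. The entries of $F_{p-1}F_{p-1}^*Y_p$ lie in the module above, so this matrix is orthogonal to $F_p-Y_p$. By convexity of $\|\cdot\|_4^4$,
\begin{align*}
\|F_p\|_4^4&\ge\|Y_p\|_4^4+4\,\mathrm{Re}\,\langle Y_pY_p^*Y_p,\,F_p-Y_p\rangle\\
&\ge\|F_{p-1}\|_4^4+\|Z_p\|_2^2-4\sqrt{n\Delta_p}\,\|Z_p\|_2
\ \ge\ \|F_{p-1}\|_4^4+\tfrac12\|Z_p\|_2^2-8n\Delta_p .
\end{align*}
Summing over $p$ and using $\|F\|_4^4\le\|F\|_2^2$ gives
\begin{equation}\label{eq:Z}
\sum_p\|Z_p\|_2^2\le18n\|F\|_2^2 .
\end{equation}

Let $m_p$ be the block column whose blocks are $\sum_ie_i\otimes g_i(v)$, for $v\in G_{[1,p-1]}$. It has entries in $V_p$ and finite $2$-norm, so~\eqref{eq:gap} applies to it by truncation. The words $vgv'^{-1}$ with $g\in H_p\setminus\{e\}$ and $v,v'\in G_{[1,p-1]}$ are distinct, whence $\|(m_pm_p^*)^\circ\|_2=\|Z_p\|_2$.

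Put $S_p=\tau(F_p^*F_p)$ and $S_p'=\tau(Y_p^*Y_p)=\tau(m_p^*m_p)$. If $T$ is the column with blocks $F_{p-1}(v)$, then $\tau(m_pm_p^*)=TT^*$ and $S_{p-1}=T^*T$. Consequently
\[
\|m_p\|_4^4=\|S_{p-1}\|_2^2+\|Z_p\|_2^2=\|S_p'\|_2^2+\|(m_p^*m_p)^\circ\|_2^2 .
\]
By orthogonality $S_p-S_p'=\tau((F_p-Y_p)^*(F_p-Y_p))$, which is positive with trace $\Delta_p$. As $S_p\le1$, we get $\|S_p\|_2^2-\|S'_p\|_2^2\le2\Delta_p$. Now~\eqref{eq:gap} yields
\[
\eta\|m_p\|_4^4\le2\|Z_p\|_2^2+\|S_{p-1}\|_2^2-\|S_p\|_2^2+2\Delta_p .
\]
By~\eqref{eq:Z} and $\|S_0\|_2^2\le\|F\|_2^2$, the right-hand sides sum to at most $39n\|F\|_2^2$. Finally, $\partial_pF^+$ is obtained from $m_p$ by projecting the row index $v$ onto $V_1\cdots V_{p-1}$ and embedding the column index isometrically. So $\|\partial_pF^+\|_4\le\|m_p\|_4$.
\end{proof}

\paragraph{Projections that almost preserve the unit ball.} A form on a full matrix algebra is tested on arbitrary contractions, which need not lie in $V_1\cdots V_k$. We will apply $P_W$ to them, for a window $W$ of random size and position, and show that the result is still close to a contraction.

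Fix $\eps\in(0,1)$ and an odd, smooth, compactly supported function $\varphi$ such that $\varphi(x)=x$ on $[0,1]$ and $\max(2-x,0)\le\varphi(x)\le\min(x,1+\eps)$ for $x\ge1$. Put $\psi(x)=x-\varphi(x)$. Then $\psi(x)$ has the sign of $x$, and
\begin{equation}\label{eq:psi}
|\psi(x)|\le|x|,\qquad\psi(x)^2\le2(|x|-1)\,|\psi(x)| .
\end{equation}
Write $\varphi(x)=\int e^{itx}\hat\varphi(t)\,dt$ and $C_\varphi=1+\int(1+t^2)|\hat\varphi(t)|\,dt$.

\begin{lemma}\label{lem:proj}
For every $\delta>0$ there is an integer $L=L(\delta,\varphi)$ with the following property. From $\TM$ one can compute $k$ and a finite list of pairs $(p,\Pi)$, where $p\in[k]$ and $\Pi$ is an orthogonal projection on $\ell_2(G)$ whose matrix is finitely supported with entries in $\Q(i)$, such that:
\begin{enumerate}
\item $\Pi$ fixes $V_1\cdots V_k$, commutes with $a\mapsto a^*$ and with multiplication by $\#_p$, and has range supported on words with $\#_p\le L$.
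\item If $\TM$ does not halt, then for every $d$ and every self-adjoint contraction $f\in L(G)\otimes M_d$,
\[
\E\,\|\psi(\Pi f)\|_2\le\delta\qquad\text{and}\qquad n^2L\;\E\,\|\partial_p\Pi f\|_4^2\le\delta,
\]
where $\E$ is the average over the list.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi_{W,\ell}$ be $P_W$ restricted to the words with $\#_W(v)\le\ell$ and $|v|\le k\ell$. We first show that, under the assumptions of item 2,
\begin{equation}\label{eq:window}
\sum_{p\in W}\|\partial_p\Pi_{W,\ell}f\|_4^4\le Cn\ell/\eta .
\end{equation}
Let $2F$ be the finite submatrix of $\partial_Wf$ on the rows and columns $\alpha$ with $\#_W(\alpha)<\ell$ and $|\alpha|\le k\ell$. Then $F$ is a self-adjoint contraction. Each coefficient of $f$ occurs in it at most $\ell$ times, so $\|F\|_2^2\le\ell$. The matrix $\partial_W\Pi_{W,\ell}f$ is obtained from $2(F^++(F^+)^*)$ in two steps. First multiply on both sides by projections, which apply $P_W$ to $\alpha$ and to $\beta^{-1}$. Then keep only the entries with
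\[
\#_W(\alpha)+\#_W(\beta)<\ell\qquad\text{and}\qquad|\alpha|+|\beta|+|W|\le k\ell .
\]
These are two block triangular truncations, and so are bounded for the Schatten $4$-norm by a universal constant~\cite{GK70}. For $p\in W$ and any $a$, the matrix $\partial_pa$ arises by applying $\partial_p$ to each entry of $\partial_Wa$, an operation that commutes with both steps. Hence~\eqref{eq:window} follows from Lemma~\ref{lem:chain}.

Let $J$ be a large integer, $\ell_j=J^{J-j}$, and $L=\ell_0$. Let $2=w_0<w_1<\dots<w_J=k$ be integers, each dividing the next, to be chosen below. Partition $[k]$ into consecutive intervals of size $w_j$, and let $W_j(p)$ be the one containing $p$. Put $\Pi_{j,p}=\Pi_{W_j(p),\ell_j}$. The list consists of the pairs $(p,\Pi_{j,p})$ with $p\in[k]$ and $1\le j\le J$.

In the range of $\Pi_{j,p}$, each $W_j(p)$-block contains exactly one $W_{j-1}(p)$-block and exactly one letter of index $p$. Item 1 and the relation $\Pi_{j,p}\le\Pi_{j-1,p}$ now follow from the explicit description of $P_W$. In particular, by Pythagoras' theorem,
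\begin{equation}\label{eq:energy}
\E\,\|\Pi_{j-1,p}f-\Pi_{j,p}f\|_2\le J^{-1/2}.
\end{equation}

Fix $j$ and $p$, and write $h=\Pi_{j,p}f$, $\Pi'=\Pi_{j-1,p}$ and $W=W_{j-1}(p)$. From~\eqref{eq:psi}, $\|f\|\le1$ and $\Pi'h=h$ we obtain
\begin{equation}\label{eq:tail}
\|\psi(h)\|_2^2\le2\langle h-f,\psi(h)\rangle\le2\|h-\Pi'f\|_2+2\|(1-\Pi')\varphi(h)\|_2 .
\end{equation}
By~\eqref{eq:number}, $\|\partial_Wh\|_2^2\le\ell_j$ and $\sum_{p'}\|\partial_{p'}h\|_2^2\le k\ell_j$. So by Claim~\ref{clm:exp}(1) and Markov's inequality, the part of $e^{ith}$ supported on $\#_W>J\ell_j$ has $2$-norm at most $2|t|J^{-1/2}$, and the same holds for the part supported on $|v|>kJ\ell_j$. Adding Claim~\ref{clm:exp}(2) and integrating against $\hat\varphi$,
\begin{equation}\label{eq:closure}
\|(1-\Pi')\varphi(h)\|_2\le C_\varphi\big(\|\partial_Wh\|_4^2+4J^{-1/2}\big).
\end{equation}
The element $\partial_Wh$ has at most $2n^{|W|}$ non-zero coefficient matrices $h_g$, and each is a submatrix of a coefficient matrix of $\partial_ph$. Therefore $\|\partial_Wh\|_4\le2n^{w_{j-1}}\|\partial_ph\|_4$. For fixed $j$, by~\eqref{eq:window}, the average of $\|\partial_ph\|_4^2$ over $p$ is at most $\gamma_j=(CnL/\eta w_j)^{1/2}$.

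Choose $w_1,w_2,\dots$ in turn so that $4n^{2w_{j-1}}\gamma_j\le J^{-1/2}$ and $n^2L\gamma_j\le\delta$. Then \eqref{eq:energy}--\eqref{eq:closure} give $\E\|\psi(h)\|_2^2\le12C_\varphi J^{-1/2}$, which is at most $\delta^2$ for a $J$ depending only on $\delta$ and $\varphi$.
\end{proof}

\paragraph{Substituting a solution of the semidefinite program.} Let $x_1,\dots,x_r$ be self-adjoint elements of a unital $C^*$-algebra $\cA$ with $\sum_ix_i^2=1$. Let $G^{(p)}$ be the free product obtained from $G$ on replacing $H_p$ by $r$ copies of it. Define a linear map $\Lambda_x:\C[G]\to\cA\otimes\C[G^{(p)}]$ on reduced words by replacing each letter $g$ of index $p$ with $\sum_ix_i\otimes g^{(i)}$. It preserves adjoints. For $B\in\cA\otimes L(G^{(p)})\otimes M_d$ put
\[
\col B=\|(\mathrm{id}_\cA\otimes\tr)(B^*B)\|^{1/2}.
\]
This norm is invariant under left multiplication by unitaries, and $\col{\Lambda_xa}=\|a\|_2$. The next lemma plays the role that the invariance principle of~\cite{MOO10} plays in the classical theory.

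\begin{lemma}\label{lem:subst}
If $h\in\C[G]\otimes M_d$ is self-adjoint and supported on words with $\#_p\le L$, then
\[
\col{\psi(\Lambda_xh)}\le\|\psi(h)\|_2+3C_\varphi n^2L\,\|\partial_ph\|_4^2 .
\]
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda_x$. For letters $g,g'$ of index $p$, let
\[
D(g,g')=\Lambda(g)\Lambda(g')-\Lambda(gg')=\sum_{i\ne j}x_ix_j\otimes g^{(i)}g'^{(j)}+1_{gg'\ne e}\sum_i(x_i^2-x_i)\otimes(gg')^{(i)} .
\]
It is supported on non-identity elements of the free product of the $r$ copies, and $\col{D(g,g')}\le3$. Now multiply two reduced words, combining letters from the middle outwards. Multiplicativity of $\Lambda$ fails only when two letters of index $p$ meet, that is, once for each way of writing the words as $\alpha g\gamma^{-1}$ and $\gamma g'\beta^{-1}$ with $\alpha,\beta,\gamma\in\cT_p$. The error made at that step is $\Lambda(\alpha)D(g,g')\Lambda(\beta^{-1})$. Summing over $\gamma$ produces a matrix product:
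\[
\Lambda(h)\Lambda(b)-\Lambda(hb)=\sum_{g,g'\ne e}\ \sum_{\alpha,\beta\in\cT_p}\Lambda(\alpha)D(g,g')\Lambda(\beta^{-1})\otimes(h_gb_{g'})_{\alpha,\beta}.
\]
Only $\#_p(\alpha)<L$ occurs. When $g$, $g'$ and $\#_p(\alpha)$ are fixed, different pairs $(\alpha,\beta)$ give terms with disjoint supports. By H\"older's inequality,
\[
\col{\Lambda(h)\Lambda(b)-\Lambda(hb)}\le3n^2L\,\|\partial_ph\|_4\,\|\partial_pb\|_4 .
\]
This also holds for $b=e^{ish}$, whose coefficients are summable against any exponential weight. Differentiating $e^{-is\Lambda h}\Lambda(e^{ish})$ in $s$ and using Claim~\ref{clm:exp}(1), we find
\[
\col{e^{it\Lambda h}-\Lambda(e^{ith})}\le3n^2L\,t^2\|\partial_ph\|_4^2 .
\]
Integration against $\hat\varphi$ bounds $\col{\varphi(\Lambda h)-\Lambda\varphi(h)}=\col{\psi(\Lambda h)-\Lambda\psi(h)}$, where the isometry $\Lambda$ is extended to the completions. The lemma follows.
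\end{proof}

Two more claims, proved in Appendix~\ref{app:approx}, let us work with finite groups and with states whose Schmidt coefficients are comparable. For a homomorphism $q:G\to Q$, a finite set $S\subseteq G$ and $f\in\C[Q]\otimes M_d$, put $f_S=\sum_{v\in S}v\otimes f(q(v))$.

\begin{claim}\label{clm:quot}
Given a finite symmetric set $S\subseteq G$ and $\delta>0$, one can compute a finite quotient $q:G\to Q$, injective on $S$, with the following property. For every $d$ and every self-adjoint contraction $f\in\C[Q]\otimes M_d$, there is a self-adjoint contraction in $L(G)\otimes M_d$ whose restriction to $S$ is within $\delta$ of $f_S$ in $2$-norm.
\end{claim}

\begin{claim}\label{clm:flat}
Let $U$ be a form on two subspaces of a group von Neumann algebra with $|U(a,b)|\le2\|a\|_2\|b\|_2$, and let $\kappa=e^{1/\eps}$. Suppose that
\begin{equation}\label{eq:flat}
\Big|\sum_{i,j}\lambda_i\mu_j\,U(a_{ij},b_{ij})\Big|\le\beta\,\frac{\|\lambda\|_2^2+\|\mu\|_2^2}{2}
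\end{equation}
for all rectangular contractions $a,b$ and all weights $\lambda_i,\mu_j\in[1,\kappa]$. Then $\jcb U\le\beta+2\eps$.
\end{claim}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\jcb u=1$, and it suffices to obtain errors $C\eps$. Let $s^*=\sdp u$.

\emph{Preparing the form.} Passing to biduals, assume that the algebras $\cA,\cB$ are unital. By~\cite[Theorem 1]{RV14}, tensoring $u$ with an embezzlement state of large dimension gives a form of the same $jcb$ norm, and sequences of value at least $s^*-\eps$ that satisfy~\eqref{eq:cons} with all $t_i=1$. Replace each element $x$ of these sequences by its self-adjoint dilation $\left(\begin{smallmatrix}0&x\\x^*&0\end{smallmatrix}\right)$, and let the form act on the upper right corners. Then add one pair $(x,0)$ and one pair $(0,y)$ to complete the sums of squares to $1$. After adjusting a phase we have a form, still called $u$, and self-adjoint $x_i,y_i$ with
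\[
\jcb u\le1,\qquad\sum_ix_i^2=1,\qquad\sum_iy_i^2=1,\qquad\sum_iu(x_i,y_i)\ge s^*-\eps .
\]
For $s\ge0$ put $c_s=\sum_{i_1,\dots,i_s}u(x_{i_1}\cdots x_{i_s},\,y_{i_1}\cdots y_{i_s})$. These products satisfy~\eqref{eq:cons}, so $|c_s|\le\sdp u\le2$.

\emph{The construction.} Let $\kappa=e^{1/\eps}$ and fix a positive rational $\delta\le\eps/(\kappa^2C_\varphi)$. Take the list from Lemma~\ref{lem:proj}, a finite symmetric set $S$ supporting all its projections, and the quotient $Q$ from Claim~\ref{clm:quot}. Let $c_{\#_p}$ be the operator that multiplies each word $v$ by $c_{\#_p(v)}$. Define
\[
T=\E\,\big[c_{\#_p}\Pi\big],\qquad U(a,b)=\sum_{v\in S}(Ta_S)(v)\,b_S(v)\qquad(a,b\in\C[Q]).
\]
Then $|U(a,b)|\le2\|a\|_2\|b\|_2$. Let $u_\TM$ be the extension of $U$ to $M_{|Q|}\times M_{|Q|}$ through the trace-preserving conditional expectation onto $\C[Q]$. It has the same $jcb$ norm as $U$.

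The construction depends on $u$ only through $c_0,\dots,c_L$, and $L$ is independent of $\TM$. Changing these numbers by at most $\eps$ changes $T$ by at most $\eps$ in operator norm, and hence changes $U$ by at most $\eps$ in $jcb$ norm. So the algorithm can use fixed approximations in $\Q(i)$, taken after undoing the normalization of $u$. We analyze the exact values.

\emph{If $\TM$ halts,} let $X=X_1\cdots X_k$, where $X_p\in V_p\otimes M_d$ is a copy of the unitary in Claim~\ref{clm:start}. Then $TX=c_1X$. On the unitaries $q(X)$ and $q(\bar X)$ and the maximally entangled state, $U$ takes the value $c_1\|X\|_2^2=c_1\ge s^*-\eps$.

\emph{If $\TM$ does not halt,} we verify~\eqref{eq:flat}. Let $a,b,\lambda,\mu$ be as there, and let $d$ be the number of rows plus the number of columns, so that $d\le\|\lambda\|_2^2+\|\mu\|_2^2$. Apply Claim~\ref{clm:quot} to the self-adjoint dilations of $a$ and $b$, obtaining $f,f'\in L(G)\otimes M_d$. For a group $\Gamma$, $B\in\cA\otimes\C[\Gamma]\otimes M_d$ and $B'\in\cB\otimes\C[\Gamma]\otimes M_d$, put
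\[
[B,B']=\sum_{v\in\Gamma}\sum_{i,j}\lambda_i\mu_j\,u\big(B(v)_{ij},B'(v)_{ij}\big),
\]
where $(i,j)$ runs over the upper right corner. This pairing satisfies
\begin{align}
|[B,B']|&\le\|\lambda\|_2\|\mu\|_2\,\|B\|\,\|B'\|&&\text{if $\Gamma$ is finite,}\label{eq:p1}\\
|[B,B']|&\le2\kappa^2d\,\col B\,\col{B'}&&\text{if $B,B'$ are self-adjoint.}\label{eq:p2}
\end{align}
Indeed, for finite $\Gamma$ the pairing is a matrix coefficient of the amplification of $u$, between $\sum_i\lambda_ie_i\otimes e_i$ and $\sum_j\mu_je_j\otimes e_j$, each tensored with the maximally entangled state on $\ell_2(\Gamma)\otimes\ell_2(\Gamma)$. The second bound is $\sdp u\le2$ applied to the entries of $B$ and $B'$.

For $(p,\Pi)$ in the list, take $B=\Lambda_x(\Pi f)$ and $B'=\Lambda_y\big(\overline{\Pi\overline{f'}}\big)$. By the definitions of $c_s$ and $T$,
\[
\E\,[B,B']=\sum_{v\in S}\sum_{i,j}\lambda_i\mu_j\,(Tf)(v)_{ij}\,f'(v)_{ij},
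\]
which differs from the sum in~\eqref{eq:flat} by at most $4\kappa^2d\delta$. We have $\col B,\col{B'}\le1$. By Lemmas~\ref{lem:proj} and~\ref{lem:subst}, both $\col{\psi(B)}$ and $\col{\psi(B')}$ have average at most $4C_\varphi\delta$.

The group $G^{(p)}$ is residually finite. Replace $B,B'$ by their images under a finite quotient map that is injective on a large ball. This preserves $[B,B']$, $\col B$ and $\col{B'}$. It changes $\col{\psi(B)}$ and $\col{\psi(B')}$ by arbitrarily little, because the images are uniformly bounded and $\psi^2$ is a uniform limit of polynomials on bounded sets. Now
\[
[B,B']=[\varphi(B),\varphi(B')]+[\psi(B),B']+[\varphi(B),\psi(B')].
\]
Apply~\eqref{eq:p1} to the first term and~\eqref{eq:p2} to the other two, noting that $\col{\varphi(B)}\le\col B$. After averaging, the left side of~\eqref{eq:flat} is at most
\[
(1+\eps)^2\|\lambda\|_2\|\mu\|_2+C\kappa^2C_\varphi\,\delta\,d .
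\]
So~\eqref{eq:flat} holds with $\beta=1+C\eps$, and Claim~\ref{clm:flat} gives $\jcb U\le1+C\eps$.
\end{proof}

\section{Two sharp thresholds}\label{sec:thresholds}

We now match each of the two Grothendieck theorems with an undecidability result.

\paragraph{Approximating the norm.} The input is a form $u$ on subspaces $E,F\subseteq M_N$, all given over $\Q(i)$. A \emph{$c$-approximation} is a number between $\jcb u$ and $c\jcb u$. It is known that $\sdp u$ is the infimum of $\|u_1\|_{cb}+\|u_2^t\|_{cb}$ over decompositions $u=u_1+u_2$, where $\|\cdot\|_{cb}$ is the multiplicative completely bounded norm and $u_2^t(b,a)=u_2(a,b)$; see~\cite{PS02}. The norm $\|u_1\|_{cb}$ is the least value of $(\Tr\rho+\Tr\sigma)/2$ over $\rho,\sigma\ge0$ such that $2\,\mathrm{Re}\,u_1(a,b)\le\Tr(\rho aa^*)+\Tr(\sigma b^*b)$ on $E\times F$. So $\sdp u$ is the value of a semidefinite program, and can be computed to any fixed relative precision in polynomial time~\cite{CJPP15,RV15}.

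\paragraph{Commuting operators.} For a form on $M_N\times M_N$, let $\|u\|_{qc}$ be the supremum of $\|\sum u(e_{ij},e_{kl})a_{ij}b_{kl}\|$ over unitary operator matrices $(a_{ij})$, $(b_{kl})$ whose entries generate commuting $C^*$-algebras. The decomposition above gives $\jcb u\le\|u\|_{qc}\le\sdp u$.

\subsection{Forms on \texorpdfstring{$C^*$}{C*}-algebras}

\begin{corollary}\label{cor:K}
For forms on full matrix algebras the following hold.
\begin{enumerate}
\item For $c>K$, a $c$-approximation can be computed in polynomial time. For $1\le c<K$, computing one is as hard as the halting problem.
\item The supremum of $\|u\|_{qc}/\jcb u$ equals $K$.
\item For $1\le c<K$, there is no computable function $d(u)$ such that $\jcb u\le c\|u_{d(u)}\|$ for all $u$.
\end{enumerate}
\end{corollary}

Item 2 measures exactly how badly Tsirelson's problem fails for these forms. Item 3 contrasts with~\cite{RV14}, where a dimension polynomial in $N$ is shown to suffice for each $c>2$. To give a sense of scale, Appendix~\ref{app:K} checks that $K\ge9\pi^2/64>1.38$.

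\begin{proof}
The algorithm for $c>K$ computes $\sdp u$. For $c<K$, choose a form $u$ and $\eps>0$ with $\sdp u-\eps>c(\jcb u+\eps)$. By Theorem~\ref{thm:main}, comparing a $c$-approximation for $u_\TM$ with a fixed rational between these two numbers decides whether $\TM$ halts. This proves item 1. Item 3 follows, since $\|u_d\|$ can be computed to any precision.

The supremum in item 2 is at most $K$. Suppose it is less than some $c<K$. The norm $\|u\|_{qc}$ is the limit of a computable sequence of upper bounds~\cite{PNA10}, and the norms $\|u_d\|$ give computable lower bounds converging to $\jcb u$. Running both sequences until their ratio falls below $c$ would produce a $c$-approximation, contradicting item 1.
\end{proof}

Up to normalization, a quantum XOR game is a Hermitian form, and its entangled bias is the $jcb$ norm~\cite{RV15}. Corollary~\ref{cor:K} remains true for Hermitian forms. To see this, replace $u_\TM$ by the form $\frac12\big(u_\TM(a_{12},b_{12})+\overline{u_\TM(a_{21}^*,b_{21}^*)}\big)$ on $M_2(M_N)\times M_2(M_N)$. This does not increase the $jcb$ norm, and in the halting case the self-adjoint dilations of the two unitaries achieve the same value as before.

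\subsection{Forms on exact operator spaces}

Subspaces of matrix algebras have exactness constant $1$, so~\cite{PS02} gives a polynomial-time $c$-approximation for every $c>4$. The next theorem shows that every $c<4$ is as hard as the halting problem.

\begin{theorem}\label{thm:exact}
For every $\eps>0$ there is an algorithm that, given $\TM$, outputs subspaces $E,F\subseteq M_N$ and a form $U$ on $E\times F$ such that $\jcb U\ge1$ if $\TM$ halts and $\jcb U\le\frac14+\eps$ otherwise.
\end{theorem}

The reason is that the norm of a semicircular element is at least twice its $2$-norm. We obtain this from an approximate version of the resolvent equation that underlies Lehner's formula~\cite{Leh99}.

\begin{proof}
It suffices to obtain an error $C\eps$. We first work inside $L(G)$, with $E=V_1\cdots V_k$, $F=\bar E$ and $U(a,b)=\sum_va(v)b(v)$. If $\TM$ halts, the unitaries $X,\bar X$ used above give the value $1$.

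Suppose that $\TM$ does not halt. Let $h\in\C[G]\otimes M_d$ be the self-adjoint dilation of a rectangular contraction with entries in $E$, and let $\sigma=\mathrm{diag}(\lambda,\mu)$ with $1\le\sigma\le\kappa$. By Claim~\ref{clm:flat} and the Cauchy--Schwarz inequality, it is enough to show that
\begin{equation}\label{eq:quarter}
\tr(h\sigma h\sigma)\le(\tfrac14+\eps)\tr\sigma^2 .
\end{equation}
By Lemma~\ref{lem:chain} there is a $p$ for which $m=\partial_ph$ satisfies $\|m\|_4^2\le\gamma:=(Cn/\eta k)^{1/2}$. Every word of $h$ has exactly one letter of index $p$, so $\|m\|_2\le1$.

Let $G'$ be the free product of the factors other than $H_p$, and let $\cE$ be the conditional expectation onto $\mathcal N=L(G')\otimes M_d$. The map $\Theta(y)=\cE(hyh)$ on $\mathcal N$ is positive, contractive on $L_1$, and self-adjoint on $L_2$. Fix $z\in(1,2)$ with $\theta:=z^2/4<\frac14+\eps$. Put $R=(z-h)^{-1}$ and $A=\cE(R)$, so that $\frac13\le A\le(z-1)^{-1}$. Implied constants below depend only on $z$.

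Write $\iota=\iota_p$ and $R_0=(z-h_e)^{-1}$. The resolvent identity
\[
\iota(R)=R_0+R_0mR_0+R_0m\,\iota(R)\,mR_0
\]
shows that $R_e=R_0+O(\gamma)$ and $\partial_pR=R_emR_e+O(\gamma)$ in $2$-norm. For a contraction $b\in\mathcal N$, the polarized form of~\eqref{eq:number} gives
\[
\tr(bhR)=\tr\big(\iota(b)m\,\partial_pR\big)=\tr\big(\iota(b)mR_emR_e\big)+O(\gamma).
\]
Both $m$ and $\iota(b)m$ vanish outside the rows and columns indexed by $G'$, and on those rows and columns $R_e$ agrees with $\iota(A)$. So the last trace equals
\[
\tr\big(\partial_p(bh)\,\partial_p(AhA)\big)=\tr(bhAhA)=\tr(b\,\Theta(A)A).
\]
Since $\cE(hR)=zA-1$, we conclude that
\[
\Theta(A)=z-A^{-1}+\Delta\le\theta A+\Delta,\qquad\|\Delta\|_1=O(\gamma).
\]
Iterating gives $\tr\Theta^j(A)=O(\theta^j+j\gamma)$. We also have $\sigma\le3\kappa A$ and $\tr\sigma^2\ge1$. For even $j$, Jensen's inequality for the spectral measure of $\Theta$ now gives
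\[
\Big(\frac{\tr(\sigma\Theta(\sigma))}{\tr\sigma^2}\Big)^j\le\frac{\tr(\sigma\Theta^j(\sigma))}{\tr\sigma^2}=O\big(\kappa^2(\theta^j+j\gamma)\big).
\]
Choosing $j$ large in terms of $\eps$, and then $k$ so large that $j\gamma\le\theta^j$, proves~\eqref{eq:quarter}.

It remains to pass to matrices. Let $\chi$ be the projection of $\ell_2(G)$ onto the words of length at most $r$, where $r\ge kn^k/\eps$. Claim~\ref{clm:local} shows that $(1-\eps)\|a\|\le\|\chi a\chi\|\le\|a\|$ for all matrices $a$ over $E$ or $F$. We output $\chi E\chi$ and $\chi F\chi$, with the form induced by $U$.
\end{proof}

\appendix

\section{Omitted proofs}\label{app}

\subsection{The initial subspace}\label{app:start}

We use the main theorem of~\cite{JNV20} in the following form, which includes the existence of a perfect projective, consistent and commuting strategy in the halting case. From $\TM$ one can compute a two-player nonlocal game, whose two question sets we take to be disjoint. Call $(x,a,y,b)$ \emph{forbidden} if the questions $x,y$ are asked with positive probability and the answers $a,b$ are rejected. If $\TM$ does not halt, every finite-dimensional entangled strategy wins with probability at most $1/2$. If $\TM$ halts, there are projective measurements $(P_{x,a})_a$ on a single finite-dimensional space with $P_{x,a}P_{y,b}=0$ for all forbidden tuples.

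We express the property of being a projection through unitarity of linear combinations, a device also used in~\cite{MR20}.

\begin{proof}[Proof of Claim~\ref{clm:start}]
Consider the vector space of scalar tuples $(\rho,(p_{x,a}))$ with $\sum_ap_{x,a}=\rho$ for every question $x$. Let $\ell$ range over the linear forms $p_{x,a}$, and the forms $p_{x,a}+p_{y,b}$ for forbidden tuples. List all forms $\pm(\rho+(\zeta-1)\ell)$ with $\zeta^4=1$, and add pairs $\pm\rho$ until the length $n$ of the list is a power of $2$. The list defines an injective linear map into $\C^n$. Identify $\C^n$ with $\C[H]$, for $H=\mathbb Z_2^{\log_2n}$, by the Fourier transform, and let $V$ be the image. The signs ensure that $\tau(V)=0$. If $\TM$ halts, substituting $\rho=1$ and $p_{x,a}=P_{x,a}$ makes every $\ell$ a projection, and hence gives a unitary in $V\otimes M_d$.

Suppose that $m$ violates~\eqref{eq:gap}. Pad it to a square matrix, and let $\rho,p_{x,a},\ell$ now denote the corresponding matrices. We use the unnormalized trace, and write $\approx$ for equality up to $n^C\eta^c$ in Hilbert--Schmidt norm, with universal $C,c>0$. Normalize $\|m\|_4=1$. Every coordinate $m_t$ then satisfies $m_tm_t^*\approx\rho\rho^*$ and $m_t^*m_t\approx\rho^*\rho$. After a small rescaling and multiplication by a unitary, we may assume that $\|\rho\|_4=1$ and $\rho\ge0$.

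Take $m_t=\rho+(\zeta-1)\ell$ and average these two relations against $\bar\zeta$. We get
\[
A_\ell:=\ell\ell^*\approx\ell\rho\qquad\text{and}\qquad\ell^*\ell\approx\rho\ell .
\]
Thus $A_\ell$ is approximately linear in $\ell$, and $\|A_\ell\|_2^2=\|\ell^*\ell\|_2^2\approx\|\rho\ell\|_2^2=\Tr(\rho^2A_\ell)$. Applying this to $p_{x,a}$, to $p_{y,b}$ and to their sum gives $\Tr(A_{x,a}A_{y,b})\approx0$ for every forbidden tuple. Also $\sigma_x:=\sum_aA_{x,a}\approx\rho^2$.

Choose POVMs $(B_{x,a})_a$ with $A_{x,a}=\sigma_x^{1/2}B_{x,a}\sigma_x^{1/2}$. The inequality $\|\sigma_x^{1/2}-\rho\|_4^2\le\|\sigma_x-\rho^2\|_2$ \cite[Theorem X.1.3]{Bha97} gives $\rho B_{x,a}\rho\approx A_{x,a}$. Let the players share the unit vector $\rho^2$ in the Hilbert--Schmidt space, and apply their POVMs by left and right multiplication. A forbidden pair of answers has probability $\Tr(\rho B_{x,a}\rho\cdot\rho B_{y,b}\rho)\approx0$, and there are at most $n$ forbidden tuples. If $\eta=n^{-C'}$ for a large universal integer $C'$, the players win with probability above $1/2$, so $\TM$ halts.
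\end{proof}

\subsection{Finite quotients, flat states and compressions}\label{app:approx}

\begin{proof}[Proof of Claim~\ref{clm:quot}]
The restrictions to $S$ of contractions in $L(G)\otimes M_d$ form a compact convex set with support function $\|\cdot\|_1$. By duality it suffices to ensure that $\|q(a)\|_1\le\|a\|_1+\delta$ whenever $a$ is supported on $S$ and $\|a\|_2\le1$. The resulting contraction can then be replaced by its real part.

Delete the singular values above $4/\delta$ from each $a(v)$. This changes both $1$-norms by at most $\delta/4$, and afterwards $a$ and $q(a)$ have norm at most $M=4|S|/\delta$. Approximate $\sqrt x$ within $\delta/4$ on $[0,M^2]$ by a polynomial of computable degree $D\ge1$. If no non-identity element of $S^{2D}$ is in the kernel of $q$, this polynomial has the same trace at $a^*a$ and at $q(a)^*q(a)$, which gives the required inequality. Since $G$ is finitely presented and residually finite, such a $q$ can be found by search.
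\end{proof}

The next argument is a variant of Connes' slicing of a state by its spectral projections~\cite{Con76}.

\begin{proof}[Proof of Claim~\ref{clm:flat}]
By the Schmidt decomposition, $\jcb U$ is the supremum of the left side of~\eqref{eq:flat} over contractions $a,b$ and unit vectors $\lambda,\mu$ with positive entries. Cut the real line into intervals of length $1/\eps$, with a uniformly random shift, and group the indices according to the interval containing $\ln\lambda_i$ or $\ln\mu_j$. By homogeneity of~\eqref{eq:flat}, the pairs $(i,j)$ that lie in a common group contribute at most $\beta$ in total.

A pair is separated with probability at most $\eps|\ln(\lambda_i/\mu_j)|$, and $\lambda\mu|\ln(\lambda/\mu)|\le(\lambda^2+\mu^2)/2$. So the expected contribution of the separated pairs is at most
\[
\eps\sum_{i,j}(\lambda_i^2+\mu_j^2)\,\|a_{ij}\|_2\|b_{ij}\|_2\le2\eps,
\]
because the squared $2$-norms along any row or column of a contraction sum to at most $1$.
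\end{proof}

The last claim is an explicit instance of operator norm localization~\cite{CTWY08}.

\begin{claim}\label{clm:local}
Let $a\in\C[G]\otimes M_d$ be supported on at most $s$ words, each of length at most $k$, and let $\chi$ project onto the words of length at most $r$. Then $\|\chi a\chi\|\ge(1-ks/r)\|a\|$.
\end{claim}

\begin{proof}
Associate with $v\in G$ the sequence in $G\sqcup\mathbb N$ that starts at $v$, deletes letters from the left until it reaches $e$, and continues with $1,2,\dots$. Let $\xi_v$ be the normalized indicator of its first $r$ terms. If $|g|\le k$, the sequences for $v$ and $gv$ agree once at most $k$ initial terms are dropped from each, so $\langle\xi_v,\xi_{gv}\rangle\ge1-k/r$.

Let $D_y$ be multiplication by $v\mapsto\xi_v(y)$. Then $\sum_yD_y^2=1$ and
\[
\Big\|a-\sum_yD_yaD_y\Big\|\le\frac kr\sum_v\|a(v)\|\le\frac{ks}{r}\|a\| .
\]
Each $D_y$ is supported on a right translate of the ball of radius $r$, and $a$ commutes with right translations. Hence $\|\sum_yD_yaD_y\|\le\|\chi a\chi\|$.
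\end{proof}

\subsection{A numerical bound}\label{app:K}

The following estimate is not used in the proofs above. The same number appears in~\cite{WW26} as the sharp constant for positive bimodule maps.

\begin{claim}
$K\ge9\pi^2/64$.
\end{claim}

\begin{proof}
Let $s_1,\dots,s_r$ be free standard semicircular elements, and put $u(a,b)=\sum_i\tau(as_i)\tau(bs_i)$ on the $C^*$-algebra they generate. Since $\|\sum_is_i^2\|\le(1+\sqrt r)^2$, we have $\sdp u\ge r/(1+\sqrt r)^2$. So it suffices to show that $\jcb u\le(8/3\pi)^2$. By the Cauchy--Schwarz inequality and dilation, we must bound $\omega=\sum_i\Tr(\sigma a_i\sigma a_i)$, where $a_i=\tau(fs_i)\in M_d$ for a self-adjoint contraction $f$, and $\sigma>0$ is diagonal with $\Tr\sigma^2=1$. We may assume $\omega>0$.

Put $b_i=\sigma a_i\sigma$ and $Y=\sum_is_i\otimes b_i$. Then $\omega=\Tr\tau(fY)\le\Tr\tau|Y|$. For $t>0$,
\[
\Tr\tau\ln|1+iY/t|=\min_{A>0}\Big\{\Tr(tA-1-\ln tA)+\tfrac12\sum_i\Tr(Ab_iAb_i)\Big\}.
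\]
Indeed, a minimizer solves $A^{-1}=t+\sum_ib_iAb_i$, whose unique positive solution is $\tau((t+iY)^{-1})$~\cite{HRS07}. Both sides therefore have derivative $\Tr(A-1/t)$ in $t$, and both vanish at infinity.

Let $g(t)>0$ solve $1/g=t+g$. Then $\int_0^\infty g^2\,dt=\frac43$ and $\int_0^\infty(tg-1-\ln tg)\,dt=\frac23$. Insert $A=D^{-1}g(tD^{-1})$ with $D=\sqrt\omega\,\sigma^2$, and integrate over $t$. Using $\int_0^\infty A_{jj}A_{ll}\,dt\le\frac43(D_{jj}D_{ll})^{-1/2}$, we obtain
\[
\frac\pi2\,\omega\le\frac\pi2\Tr\tau|Y|\le\frac23\Tr D+\frac23\sum_{i,j,l}\frac{|(b_i)_{jl}|^2}{\sqrt{D_{jj}D_{ll}}}=\frac43\sqrt\omega .\qedhere
\]
\end{proof}

\end{document}
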